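\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{exam}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}
\title{Removable sets and Wiener's test for degenerate elliptic equations of conformal type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}
A compact set is removable for bounded harmonic functions exactly when its Newtonian capacity vanishes, and a boundary point is regular for the Dirichlet problem exactly when Wiener's series diverges. The same answers hold for $\Delta u=H(x,u,\nabla u)$ with $H$ of quadratic growth in $\nabla u$, because the substitution $u\mapsto e^{\lambda u}$ absorbs the gradient term.

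Caffarelli, Li and Nirenberg \cite{CLN} studied singular solutions of degenerate equations which, after a change of the sign of $u$, read
\begin{equation}\label{eqL}
\nabla^2u+L(x,u,\nabla u)\in\partial U ,
\end{equation}
with $U$ an open set of symmetric matrices. The model is the Schouten tensor of a conformal metric $e^{-2u}g$,
\begin{equation}\label{sch}
W[u]=\nabla^2u+du\otimes du-\tfrac12|\nabla u|^2g+A_g ,
\end{equation}
together with the cone $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. Here the substitution does not help. It produces a multiple of $du\otimes du$, which lies on $\partial\Gamma_k$ when $k\ge2$, whereas the term to be absorbed is a multiple of $|\nabla u|^2g$.

We prove that quadratic gradient terms can nevertheless be absorbed, for every rotation invariant convex cone. This leads to necessary and sufficient conditions for removability and for boundary regularity. For the $\sigma_k$-Yamabe equation on an arbitrary Riemannian manifold, both are expressed by a classical capacity.

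Let $(\mathcal M,g)$ be a smooth Riemannian manifold of dimension $n\ge2$. Let $\Gamma\ne\mathcal S^{n\times n}$ be a closed convex cone of symmetric matrices which contains the nonnegative matrices and is invariant under $O(n)$. Set
$$
P(X)=\max\{t: X-tI\in\Gamma\},\qquad P[u]=P(\nabla^2u).
$$
Thus $P[u]\ge0$ means $\nabla^2u\in\Gamma$. Examples are $\overline\Gamma_k$ and the cones $\{\lambda_1+\dots+\lambda_k\ge0\}$, where $\lambda_1\le\dots\le\lambda_n$ are the eigenvalues. Differential inequalities are understood in the viscosity sense. Those with ``$\ge$'' refer to upper semicontinuous (USC) functions, tested from above. Balls are geodesic, and a ball is \emph{small} if its radius is below a threshold determined by the metric near its center.

\begin{thm}\label{T1}
There is $\kappa=\kappa(n)\in(0,\frac12)$ with the following property. Let $B_r$ be a small ball, and let $u\in USC(B_r)$ satisfy
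$$
-1\le u\le0,\qquad P[u]\ge-\kappa|\nabla u|^2 .
$$
Then there is $w\in USC(B_{r/2})$ such that
$$
2u\le w\le \tfrac12u,\qquad P[w]\ge\kappa|\nabla w|^2 .
$$
\end{thm}

No ellipticity constant enters. The function $w$ is built from local modifications of $u$ at all scales.

\begin{rem}\rm
Invariance under the unitary group would not suffice. In $\mathbb C^2$, take the cone defining plurisubharmonic functions. Let $u=u(z_1)$ be subharmonic, with $-1\le u\le0$, $u(0)=-\frac1{10}$ and $\liminf_{z_1\to0}u=-1$. If $w$ existed, its mollifications would satisfy $\Delta_{z_2}w\ge2\kappa|\nabla w|^2$. The average of $w$ against a cutoff function in $z_2$ would then be Lipschitz in $z_1$, which is incompatible with $2u\le w\le u/2$.
\end{rem}

\subsection{Singular sets and boundary points}
We consider equations $F[u]:=F(x,u,\nabla u,\nabla^2u)=0$, with $F$ continuous. We assume that for $s$ in any bounded set there is $K\ge1$ such that
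\begin{align}
&F(x,s,p,X+Y)\ge F(x,s,p,X)+P(Y),\label{F1}\\
&|F(x,s,p,X)-F(x,s,q,X)|\le K(1+|p|+|q|)|p-q|,\label{F2}\\
&|F(x,s,p,X)-P(X)|\le K(1+|p|^2).\label{F3}
\end{align}

\begin{exam}\label{ex}\rm
Let $U\ne\emptyset,\mathcal S^{n\times n}$ be open and $O(n)$-invariant, with $U+\Gamma\subset U$. Let $L$ be continuous, with $|\partial_pL|\le C(1+|p|)$ for bounded $(x,s)$. Then \eqref{eqL} is the equation $F[u]=0$ for
$$
F=\sup\{t:X+L(x,s,p)-tI\in U\}.
$$
Locally in $x$, this $F$ satisfies \eqref{F1} and \eqref{F2}, and also \eqref{F3} if $U\subset\Gamma$. The same holds for $\Gamma=\overline\Gamma_k$ and $U=\{X\in\Gamma_k:\sigma_k(X)>h(x,s)\}$, with $h\ge0$ continuous. This covers the $\sigma_k$-Yamabe equation
\begin{equation}\label{yam}
\sigma_k(W[u])=e^{-2ku},\qquad W[u]\in\Gamma_k ,
\end{equation}
its counterpart in the negative cone, and the equations $W[u]\in\partial\Gamma$.
\end{exam}

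\begin{definition}
A closed set $E$ is \emph{$\Gamma$-polar} if each of its points is the center of a ball in which there is a USC function $v\not\equiv-\infty$ with $P[v]\ge0$ and $v=-\infty$ on $E$. It is \emph{removable for $F$} if, for every open set $O$, every bounded continuous solution of $F[u]=0$ in $O\setminus E$ extends to a continuous solution in $O$.
\end{definition}

\begin{thm}\label{T2}
Let $F$ satisfy \eqref{F1}--\eqref{F3}. A closed nowhere dense set is removable for $F$ if and only if it is $\Gamma$-polar. The extension is then locally Lipschitz.
\end{thm}

Theorems 1.5 and 1.6 of \cite{CLN} give a strong comparison principle for \eqref{eqL} across a point or a submanifold, under an auxiliary hypothesis on the singular function. We obtain their conclusion across any $\Gamma$-polar set, with no such hypothesis. Our assumptions on $L$ and $U$ are different, so those theorems are not contained in the next one.

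\begin{thm}\label{T3}
Let $F$ satisfy \eqref{F1} and \eqref{F2}, and be Lipschitz in $s$ on bounded sets. Let $E$ be closed and $\Gamma$-polar. Suppose that $u\in C(O\setminus E)$ and $v\in C^2(O)$ satisfy
$$
F[u]\ge0\ge F[v],\qquad u<v\qquad\text{in }O\setminus E .
$$
Then $\limsup_{x\to x_0}(u-v)(x)<0$ for every $x_0\in E\cap O$.
\end{thm}

We turn to the Dirichlet problem. For degenerate equations one assumes that the boundary data are attained by a subsolution. The question is then whether the Perron solution exceeds them.

\begin{definition}
Let $\Omega$ be open. A point $x_0\in\partial\Omega$ is \emph{regular for $F$} if
$$
\limsup_{x\to x_0}\ \sup_{v\in\mathcal V}v(x)\le\varphi(x_0)
$$
whenever $B$ is a small ball centered at $x_0$, $\varphi$ is continuous on $\partial(\Omega\cap B)$, and $\mathcal V$ is a uniformly bounded family of subsolutions in $\Omega\cap B$, each satisfying $\limsup_{x\to y}v(x)\le\varphi(y)$ for all $y\in\partial(\Omega\cap B)$.
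\end{definition}

For a closed set $E$, let $\mathcal U(E,x,r)$ consist of the functions $v\in USC(B_{8r}(x))$ such that $-1\le v\le0$, $P[v]\ge0$, and $v=-1$ in a neighborhood of $E\cap\overline B_r(x)$. Put
$$
\gamma(E,x,r)=\inf\Big\{-\sup_{B_{2r}(x)}v:\ v\in\mathcal U(E,x,r)\Big\}.
$$
This capacity density involves $\Gamma$ but not $F$.

\begin{thm}\label{T4}
Let $F$ satisfy \eqref{F1}--\eqref{F3}. A point $x_0\in\partial\Omega$ is regular for $F$ if and only if
$$
\sum_{j\ \rm large}\gamma(\mathcal M\setminus\Omega,x_0,2^{-j})=\infty .
$$
When the series converges, regularity fails for data $\varphi$ given by a smooth subsolution.
\end{thm}

\subsection{The $\sigma_k$ equations}
Let $\Cp$ be the Bessel capacity $C_{\alpha,p}$ in $\mathbb R^n$ with $\alpha=\frac{2k}{k+1}$ and $p=k+1$; see \cite{AH}. It vanishes on sets of finite $(n-2k)$-dimensional measure and is positive on sets of larger dimension. Write
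$$
E_{x,r}=r^{-1}\exp_x^{-1}(E\cap\overline B_r(x))\subset\mathbb R^n .
$$

\begin{thm}\label{T5}
Let $\Gamma=\overline\Gamma_k$, $1\le k\le n/2$. There is $C=C(n)$ such that, for every metric $g$, every closed set $E$ and all small $r$,
$$
C^{-1}\Cp(E_{x,r})\le\gamma(E,x,r)^k\le C\Cp(E_{x,r}).
$$
\end{thm}

\begin{cor}\label{C1}
Let $n\ge3$ and $1\le k\le n/2$, and let $g$ be arbitrary.

{\rm(a)} Let $E$ be closed and nowhere dense. Every bounded smooth solution of \eqref{yam} in $O\setminus E$ extends smoothly to $O$, for every open set $O$, if and only if $\Cp(E)=0$ in local coordinates.

{\rm(b)} A point $x_0\in\partial\Omega$ is regular for \eqref{yam} if and only if
$$
\sum_{j\ \rm large}\Cp\big((\mathcal M\setminus\Omega)_{x_0,2^{-j}}\big)^{1/k}=\infty .
$$
The same two criteria hold for viscosity solutions of $W[u]\in\partial\Gamma_k$ and of the $\sigma_k$-Yamabe equation in the negative cone.
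\end{cor}

For $k<n/2$ the condition in (b) takes the familiar form
$$
\int_0\left(\frac{\Cp(B_r(x_0)\setminus\Omega)}{r^{n-2k}}\right)^{1/k}\frac{dr}r=\infty .
$$

The closest earlier work concerns $\sigma_k(D^2u)$ in Euclidean space, without gradient terms. Building on the Hessian measures of Trudinger and Wang \cite{TW}, Labutin \cite{La} proved Wolff potential estimates and a Wiener criterion, in analogy with the theorem of Kilpel\"ainen and Mal\'y \cite{KM}. Phuc and Verbitsky \cite{PV} identified the capacity with $\Cp$. For flat $g$, Theorem \ref{T5} is essentially contained in these papers, and our proof for general $g$ uses their ideas.

Harvey and Lawson \cite{HL} proved that sets which are polar for a monotonicity cone of the equation are removable; see also \cite{AGV}. Because of the quadratic terms, $\{\nabla^2u\in\Gamma\}$ is not a monotonicity cone for \eqref{sch}. For \eqref{yam} on a flat background, Gonz\'alez \cite{Go} gave sufficient conditions for a solution to be bounded near a singular set. Point singularities and comparison principles for $W[u]\in\partial\Gamma$ are treated in \cite{LN,LNW}, and uses of $p$-Laplace potential theory in conformal geometry are surveyed in \cite{MQ}. We know of no earlier necessary and sufficient condition in either part of Corollary \ref{C1} for $k\ge2$. We do not attempt to describe unbounded solutions near $E$.

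The proof of Theorem \ref{T1} uses the concave penalization of Ishii and Lions \cite{IL}, and sup-convolutions of variable radius in the spirit of Caffarelli \cite{C}. It is known that rotation invariance can replace uniform ellipticity in gradient estimates; see \cite{CW} and, for truncated Laplacians, \cite{X}. The Lipschitz estimate in Section 3.2 is of that kind. The new step is the weighted sum \eqref{defw}.

Section 2 contains the proof of Theorem \ref{T1}, and Section 3 those of Theorems \ref{T2} and \ref{T3}. Sections 4 and 5 treat Theorems \ref{T4} and \ref{T5}. Appendix A gives a lemma on reflections, and Appendix B completes the proof of Corollary \ref{C1}.

\section{Proof of Theorem \ref{T1}}

\subsection{}
In a small ball we use normal coordinates at the center. Then $g\le\nabla^2|x|^2\le3g$. After the radius is rescaled to $1$, the metric is as close to the Euclidean one in $C^2(B_{20})$ as we please. In this section $c$ and $C$ depend only on $n$.

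By duality,
$$
P(X)=\min_{a\in\mathcal A}\tr(aX),\qquad
\mathcal A=\{a\ge0:\ \tr a=1,\ \tr(aY)\ge0\ \ \forall\, Y\in\Gamma\}.
$$
The set $\mathcal A$ is compact, convex and $O(n)$-invariant, so it contains $I/n$. Hence $P$ is superadditive and positively homogeneous, and $\lambda_1(X)\le P(X)\le\frac1n\tr X$.

Suppose that $m-1\le u\le m$ and $P[u]\ge-|\nabla u|^2$ in a small ball $B_R$. Then $1-e^{n(u-m)}$ is superharmonic and comparable to $m-u$. By the weak Harnack inequality, for any ball $B'\subset B_{3R/4}$ of radius $\rho$,
\begin{equation}\label{WH}
m-\sup_{B'}u\le C\rho^{-n}\int_{B_{3R/4}}(m-u)\le C\Big(\frac R\rho\Big)^n\Big(m-\sup_{B_{3R/4}}u\Big).
\end{equation}
If $P[u]\ge0$, the lower bound on $u$ is not needed.

We use the standard properties of viscosity solutions \cite{CIL}. In particular, a semiconvex function which is a subsolution almost everywhere is a viscosity subsolution. The theorem on sums, on a manifold \cite{AFS}, gives the following.

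\medskip
\noindent{\bf(S)}\ {\it Let $u,v$ be USC and $\varphi\in C^2$, and let $u+v-\varphi$ have a finite local maximum at $\bar x$. Then there are points $x_i,y_i\to\bar x$, with $u(x_i)\to u(\bar x)$, and limiting superjets $(p_i,X_i)$ of $u$ at $x_i$ and $(q_i,Y_i)$ of $v$ at $y_i$, such that, after parallel transport,}
$$
p_i+q_i\to\nabla\varphi(\bar x),\qquad X_i+Y_i\le\nabla^2\varphi(\bar x)+o(1).
$$
For instance, the inequality $P[u]\ge0$ is preserved under sums.

\subsection{}
For a ball $B$, let $\lambda B$ be the concentric ball with $\lambda$ times the radius.

\begin{lem}\label{L1}
There are positive constants $\kappa_0,c_0,C_1$, depending only on $n$, with the following property. Let $B$ be a small ball of radius $h$, let $0<d\le2$, and let $u\in USC(2B)$ satisfy
$$
m-1\le u\le m,\qquad \sup_Bu\ge m-d,\qquad P[u]\ge-\kappa_0|\nabla u|^2 .
$$
Then there is $G\in USC(2B)$ such that

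{\rm(i)} $u\le G\le m$, and $G=u$ outside $B$;

{\rm(ii)} $G$ is continuous in $B$, with Lipschitz constant at most $C_1d/h$ in $\frac12B$;

{\rm(iii)} $P[G]\ge c_0(|\nabla G|^2+dh^{-2})$ in the open set $\{G>u\}$;

{\rm(iv)} $G$ is locally semiconvex if $u$ is.
\end{lem}

At a point where $G=u$, a test function for $G$ is also one for $u$. So $G$ satisfies every differential inequality which holds for $u$ and is implied by (iii).

\medskip
\pf Let $h=1$ and $m=0$. Define $\omega$ by $\omega(0)=0$ and $\omega'(t)=(1+\sqrt t)^{-1}$. Then
$$
\beta(t):=-\frac{t\omega''}{\omega'}=\frac{\sqrt t}{2(1+\sqrt t)},\qquad \omega(t)\ge\sqrt t-1,
$$
and $\omega(9t)-\omega(t)\ge2\sqrt t$ for $t\ge1$. We shall choose $\ep$ small, and then $\delta_0\le\ep$ much smaller. For $x\in B_1$ put
$$
\eta=1-|x|^2,\qquad\delta=\delta_0\eta^{2n+1},\qquad\Psi(x,y)=d\,\omega\Big(\frac{|y-x|}{\delta(x)}\Big),
$$
$$
G(x)=\sup_{y\in B_2}\,[u(y)-\Psi(x,y)] .
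$$
Put $G=u$ outside $B_1$. Properties (i) and (ii) are clear.

Let $\rho=\ep\eta(x)$. By \eqref{WH}, $G(x)\ge-Cd\rho^{-n}-d\,\omega(\rho/\delta)$. Points with $|y-x|\ge9\rho$ contribute at most $-d\,\omega(9\rho/\delta)$. Since $\sqrt{\rho/\delta}=\sqrt{\ep/\delta_0}\,\eta^{-n}$, this is strictly less than $G(x)$ when $\delta_0$ is small. Thus the supremum is attained, and every maximizer satisfies
\begin{equation}\label{near}
|y-x|\le9\ep\eta(x).
\end{equation}
In particular $G$ is USC across $\partial B_1$.

Suppose $G(\bar x)>u(\bar x)$, and let $\bar y\ne\bar x$ be a maximizer. Write
$$
r=|\bar y-\bar x|,\quad e=\frac{\bar y-\bar x}r,\quad t=\frac r{\delta(\bar x)},\quad \beta=\beta(t),\quad p=\frac{d\,\omega'(t)}{\delta(\bar x)} .
$$
Note that $d\,\omega(t)\le1$. The function $u(x+\delta(x)te)-d\,\omega(t)$ touches $G$ from below at $\bar x$, and $t$ is bounded in terms of $d$. At the remaining points $u$ itself touches $G$ from below. This gives (iv).

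For $t\le1$ we have $\beta\ge\sqrt t/4$ and $r=t\delta\le t\ep\eta$. For $t\ge1$ we have $\beta\ge1/4$ and \eqref{near}. In both cases
\begin{equation}\label{sizes}
r^2\le C\ep^2\beta^3\eta^2,\qquad \frac{\beta^2}r\ge\frac c\ep,\qquad\frac{p\beta^2}r\ge cd .
\end{equation}
Also, because $d(1+\sqrt t)\le d\,\omega(t)+2d\le5$,
\begin{equation}\label{sizes2}
\frac{p\beta^2}r=\frac{p^2}{4d(1+\sqrt t)}\ge\frac{p^2}{20}.
\end{equation}

Let $\varphi$ touch $G$ from above at $\bar x$, and let $a=\sum\xi_i\otimes\xi_i$ be any element of $\mathcal A$ at $\bar x$. Take the isometry $Q$ of Lemma \ref{LA}, with $\beta/2$ in place of $\beta$, and put $\zeta_i=Q\xi_i-\xi_i$. The function $\Phi$ defined by
$$
\Phi(\bar y+Q\xi)=\varphi(\bar x+\xi)+\Psi(\bar x+\xi,\bar y+Q\xi)
$$
touches $u$ from above at $\bar y$. As $\varphi+\Psi(\cdot,\bar y)$ has a minimum at $\bar x$, we have
$$
D\Phi(\bar y)=pe,\qquad |D\varphi(\bar x)|\le p(1+Cr/\eta)\le2p .
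$$

Let a dot denote $d/ds$ at $s=0$ along $(\bar x+s\xi_i,\bar y+sQ\xi_i)$, and let $\ell=\log(|y-x|/\delta(x))$. With $\perp$ the projection orthogonal to $e$,
$$
\dot\ell=\frac{e\cdot\zeta_i}r+O(\eta^{-1}),\qquad\ddot\ell=\frac{|\zeta_i^\perp|^2-(e\cdot\zeta_i)^2}{r^2}+O(\eta^{-2}).
$$
Hence
$$
\ddot\Psi=pr\big[(1-\beta)\dot\ell^{\,2}+\ddot\ell\,\big]
\le pr\left[-\frac{\frac\beta2(e\cdot\zeta_i)^2-|\zeta_i^\perp|^2}{r^2}+\frac C{\beta\eta^2}\right].
$$
By Lemma \ref{LA} and the first inequality in \eqref{sizes}, the sum over $i$ is at most $-cp\beta^2/r$ when $\ep$ is small.

By rotation invariance, $\sum Q\xi_i\otimes Q\xi_i$ belongs to $\mathcal A$ at $\bar y$. The inequality for $u$ therefore yields
$$
\sum_i\nabla^2\varphi(\xi_i,\xi_i)\ge c\,\frac{p\beta^2}r-C\kappa_0p^2-Cp ,
$$
where the last term accounts for the Christoffel symbols. For small $\ep$ and $\kappa_0$, \eqref{sizes} and \eqref{sizes2} bound the right side below by $c(p^2+d)$. This proves (iii). \eop

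\begin{cor}\label{C2}
Let $u\in C^2(2B)$ satisfy $u\le m$, $\sup_Bu\ge m-d$ and $0\le P[u]<c_0dh^{-2}$, where $d>0$. Then $|\nabla u|\le C_1d/h$ in $\frac12B$.
\end{cor}

\pf Truncate $u$ from below without changing it near $\overline B$. After division by a large constant, Lemma \ref{L1} applies. A positive maximum of $G-u$ would contradict (iii). So $G=u$, and we use (ii). \eop

\subsection{}
\noindent{\bf Proof of Theorem \ref{T1}.}\ Let $r=1$, and take $\kappa\le\min\{\kappa_0/2,c_0\}$.

\medskip
\noindent{\it Step 1.}\ Assume first that in $B_{9/10}$ the function $u$ is Lipschitz and semiconvex, with $-1\le u\le0$ and $P[u]\ge-2\kappa|\nabla u|^2$. Fix $\eta\in(0,1)$.

Let $h_j=2^{-j}$ for $6\le j\le J$, where $J$ is so large that $\eta h_J^{-1/2}\ge\operatorname{Lip}u$. For each $j$ choose a family of balls $B$ of radius $h_B=h_j$, centered in $B_{1/2}$, with overlap at most $C$, such that the balls $\frac12B$ cover $B_{1/2}$. Set
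$$
d_B=\sup_{2B}u-\sup_Bu+\eta\sqrt{h_B},\qquad d_*=\eta-\sup_{B_{1/2}}u .
$$
Let $G_B$ be given by Lemma \ref{L1} with $m=\sup_{2B}u$ and $d=d_B$, and extend it by $u$. With $\ep=\ep(n)$ to be fixed, define in $B_{1/2}$
\begin{equation}\label{defw}
w=u+\ep\sum_Bd_B\,(G_B-u)+\ep d_*^2(|x|^2-1).
\end{equation}
The sum is finite, but we must still check that $w$ is semiconvex.

Write $m(x,\rho)=\sup_{B_\rho(x)}u$. If $x\in B$, then \eqref{WH} gives
$$
d_B\le C[m(x,8h_B)-m(x,4h_B)]+\eta\sqrt{h_B}.
$$
The same holds for $x\in\overline B$. These differences telescope over the scales, so
\begin{equation}\label{pack}
\sum_{\overline B\ni x}d_B\le C(|u(x)|+\eta).
\end{equation}
We also have $0\le G_B-u\le1$ and $d_*\le|u(x)|+\eta$. Thus we can fix $\ep$ so that
\begin{equation}\label{close}
\ep\sum_{\overline B\ni x}d_B\le1,\qquad |w-u|\le\tfrac12(|u|+\eta).
\end{equation}
Near any point, $w$ is then a convex combination of $u$ and the $G_B$, plus a smooth function. So $w$ is locally semiconvex.

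Let $x\in B_{1/2}$ be a point where $u$ and all the $G_B$ are twice differentiable, and let $\mathcal I=\{B:G_B(x)>u(x)\}$. For $B\notin\mathcal I$ we have $\nabla G_B=\nabla u$ and $\nabla^2G_B\ge\nabla^2u$ at $x$. We claim that
\begin{equation}\label{key}
|\nabla u(x)|^2\le C\Big(d_*^2+\sum_{B\in\mathcal I}d_B^2h_B^{-2}\Big).
\end{equation}
For each $j$ pick a ball $B^j$ of the $j$th family with $x\in\frac12B^j$. Since $2B^{j+1}\subset2B^j$ and $B^{j+1}\subset\frac32B^j$, \eqref{WH} gives $d_{B^{j+1}}\le Cd_{B^j}$. It also gives $d_{B^6}\le Cd_*$. If no $B^j$ belongs to $\mathcal I$, then (ii) gives $|\nabla u(x)|\le Cd_*$. Otherwise let $j$ be the largest index with $B^j\in\mathcal I$. If $j=J$, then $|\nabla u(x)|\le d_{B^j}/h_j$ by the choice of $J$. If $j<J$, then (ii) for $B^{j+1}$ gives $|\nabla u(x)|\le Cd_{B^j}/h_j$. This proves \eqref{key}.

Let $\theta=\ep\sum_{\mathcal I}d_B\le1$, and set
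$$
S=|\nabla u|^2+\sum_{\mathcal I}d_B|\nabla G_B|^2+d_*^2 .
$$
Superadditivity of $P$, (iii) and \eqref{key} give, at $x$,
$$
P[w]\ge(1-\theta)P[u]+\ep\sum_{\mathcal I}d_BP[G_B]+\ep d_*^2\ge(c\ep-2\kappa)S .
$$
By convexity of $|p|^2$ we have $|\nabla w|^2\le CS$. Hence $P[w]\ge\kappa|\nabla w|^2$ at $x$, provided $\kappa=\kappa(n)$ is small. This holds almost everywhere, and so in the viscosity sense.

\medskip
\noindent{\it Step 2.}\ For general $u$ let
$$
u_\eta(x)=\sup_{y\in B_1}\Big[u(y)-\frac{|x-y|^2}{2\eta}\Big].
$$
These functions are semiconvex, take values in $[-1,0]$, and decrease to $u$ as $\eta\to0$. Transfer a test function from $\bar x$ to a maximizer $\bar y$ as in Lemma \ref{L1}, now with $Q=g(\bar y)^{-1/2}g(\bar x)^{1/2}$. With $p=|\bar x-\bar y|/\eta$ we have $|Q-I|\le C\eta p$. The second derivatives of the penalty and the difference of the Christoffel terms are therefore both $O(\eta p^2)$. It follows that $P[u_\eta]\ge-2\kappa|\nabla u_\eta|^2$ in $B_{9/10}$ for small $\eta$.

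Apply Step 1 to $u_\eta$, and let $w$ be the relaxed upper limit of the resulting functions as $\eta\to0$. The differential inequality passes to the limit, and \eqref{close} gives $2u\le w\le u/2$. \eop

\section{Proof of Theorem \ref{T2} and Theorem \ref{T3}}

\subsection{}
Let $E$ be $\Gamma$-polar and $x_0\in E$. Near $x_0$ take $v_0\le0$ as in the definition. It is subharmonic, hence finite on a dense set $\Sigma$. Apply Theorem \ref{T1} to
$$
\psi_j=\max\{v_0/j,-1\}.
$$
In a fixed small ball $B$ about $x_0$ we obtain functions $w_j$ with
\begin{equation}\label{bar}
\begin{gathered}
-2\le w_j\le0,\qquad P[w_j]\ge\kappa|\nabla w_j|^2,\\
w_j\le-\tfrac12\ \text{ near }E,\qquad w_j\to0\ \text{ on }\Sigma .
\end{gathered}
\end{equation}

\begin{lem}\label{L2}
Assume \eqref{F1} and \eqref{F2}, with constant $K$ for $|s|\le T$, and let $\ep\le\kappa/(2K)$. Let $u\in C(B\setminus E)$ satisfy $F[u]\ge0$. If $u+\ep w_j-\varphi$ has a local maximum at $x\notin E$, where $\varphi\in C^2$ and $|u(x)|<T$, then at $x$
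$$
F(x,u(x),\nabla\varphi,\nabla^2\varphi)\ge-C(n,K)\,\ep\,(1+|\nabla\varphi|^2).
$$
If $u$ is bounded above, its USC envelope $u^*$ satisfies $F[u^*]\ge0$ in $B$. The symmetric statements hold for supersolutions, with $u-\ep w_j$.
\end{lem}

\pf Take jets as in (S), and drop their index. Then $P(Y)\ge(\kappa/\ep)|q|^2$, so
$$
F(\cdot,u,p+q,X+Y)\ge\frac\kappa\ep|q|^2-K(1+2|p+q|+|q|)|q|\ge-C\ep(1+|p+q|^2).
$$
Passing to the limit gives the first assertion. For supersolutions use $F(\cdot,X-Y)\le F(\cdot,X)-P(Y)$, which follows from \eqref{F1}.

Now let $u^*-\varphi$ have a strict maximum $0$ at $\bar x$ in a closed ball about $\bar x$. By \eqref{bar} and the continuity of $u$ off $E$, the supremum of $u+\ep w_j-\varphi$ in that ball tends to $0$ as $j\to\infty$. Near $E$ this function is at most $-\ep/2$. So for large $j$ the supremum is attained at a point $x_j\notin E$, with $x_j\to\bar x$ and $u(x_j)\to u^*(\bar x)$. Apply the first assertion, and let $j\to\infty$ and then $\ep\to0$. \eop

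\noindent{\bf Proof of Theorem \ref{T3}.}\ By Lemma \ref{L2}, $u^*$ is a subsolution near $x_0$. We have $u^*\le v$, with equality possible only on $E$. Suppose $u^*(x_0)=v(x_0)$.

Fix $d$ with $(1+C_1)d<1$. Given a small $h$, choose $j$ with $\sup_{B_{h/2}(x_0)}\psi_j\ge-d$. Let $G$ be given by Lemma \ref{L1} for $\psi_j$ in $B_h(x_0)$, with $m=0$. By (ii), $G(x_0)>-1$.

For $s>0$ let $x_s$ maximize $u^*-v+sG$ on $\overline B_h(x_0)$. Comparison with the value at $x_0$ gives
$$
-s\le(u^*-v)(x_s)\le0,\qquad G(x_s)\ge G(x_0)>-1 .
$$
As $s\to0$ the points $x_s$ approach $E$, near which $\psi_j=-1$. So for small $s$ they lie in the open set $\{G>\psi_j\}\subset B_h(x_0)$. Apply (S) at $x_s$, and denote the jets of $sG$ by $(sq_i,sY_i)$. From (iii) and the hypotheses on $F$ we get
$$
0\ge F[v](x_s)\ge sc_0(|q_i|^2+dh^{-2})-Cs|q_i|(1+s|q_i|)-Cs-o(1)
$$
as $i\to\infty$, with $C$ independent of $h$ and $s$. This is impossible if $h$ and $s$ are small. \eop

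\subsection{}
We prove that a $\Gamma$-polar set is removable. Let $u$ be a bounded continuous solution in $B\setminus E$. By Lemma \ref{L2} it suffices to show that $u$ is Lipschitz near $x_0$. Rescale so that $B=B_2$. Fix a small $\ep$. By Lemma \ref{L2} and \eqref{F3}, the functions $u_\pm=u\pm\ep w_j$ satisfy
$$
P[u_+]\ge-K'(1+|\nabla u_+|^2),\qquad P[u_-]\le K'(1+|\nabla u_-|^2)
$$
off $E$, with $K'\ge1$ independent of $j$.

Define $\vartheta$ by $\vartheta(0)=0$ and $\vartheta'(t)=\lambda^{-1}(1+\sqrt t)^{-2}$, where $\lambda$ is a large multiple of $K'$. This function is unbounded, so there is $T$ with $\vartheta(T)>\operatorname{osc}u$. Let $A=1+16\operatorname{osc}u$, and choose $\Lambda\ge8T$ with $\Lambda\vartheta'(T)\ge A$. For $z\in B_{1/2}\setminus E$ put
$$
\Phi(x,y)=\vartheta(\Lambda|x-y|)+A|y-z|^2,\qquad
S=\sup_{x,y\in\overline B_1\setminus E}[u(x)-u(y)-\Phi(x,y)].
$$
It is enough to show $S\le0$, for then $u(x)-u(z)\le\Lambda\lambda^{-1}|x-z|$.

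Suppose $S>0$. By \eqref{bar}, for large $j$ the supremum of $u_+(x)-u_-(y)-\Phi$ exceeds $\max\{0,S-\ep/4\}$. If $x$ or $y$ is near $E$, this function is at most $S-\ep/2$. So it attains a positive maximum at points $\bar x,\bar y\notin E$. These points are distinct and lie in $B_1$, and $t=\Lambda r\le T$, where $r=|\bar x-\bar y|$. Put
$$
p=\Lambda\vartheta'(t)\ge A,\qquad \beta=-\frac{t\vartheta''(t)}{\vartheta'(t)}=\frac{\sqrt t}{1+\sqrt t}.
$$
Then $p\beta^2/r=\lambda p^2$.

The theorem on sums, in coordinates, gives a superjet of $u_+$ at $\bar x$ and a subjet of $u_-$ at $\bar y$, both limiting. Their gradients are $O(p)$, and their Hessians $X,Y$ satisfy $X\oplus(-Y)\le D^2\Phi+I$. By the inequality for $u_-$, some $a=\sum\xi_i\otimes\xi_i\in\mathcal A$ at $\bar y$ has $\sum Y(\xi_i,\xi_i)\le CK'p^2$. Take the isometry $Q$ of Lemma \ref{LA} from $\bar y$ to $\bar x$. The inequality for $u_+$ gives $\sum X(Q\xi_i,Q\xi_i)\ge-CK'p^2$. Therefore
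$$
-CK'p^2\le\sum_i\big[X(Q\xi_i,Q\xi_i)-Y(\xi_i,\xi_i)\big]\le-c\,\frac{p\beta^2}r+Cpr+CA\le(C-c\lambda)p^2 ,
$$
with $c,C$ depending only on $n$. This is false for our choice of $\lambda$.

\subsection{}
We first record how \eqref{F3} is used, here and in Section 4. In a ball $B_R$ with $R$ small in terms of $K$, let
$$
b=2K(R^2-|x|^2).
$$
Then $|\nabla b|\le\frac12$ and $2Kg\le-\nabla^2b\le6Kg$. So $b$ is a strict supersolution and $-b$ a strict subsolution, whatever value in the range of validity of $K$ is given to the variable $s$. Moreover,
\begin{align}
F[v]\ge0\quad&\Longrightarrow\quad P[v-b]\ge-2K|\nabla(v-b)|^2,\label{down}\\
P[z]\ge2K|\nabla z|^2\quad&\Longrightarrow\quad F[z-b]\ge0.\label{up}
\end{align}
If $0<\ep\le\kappa/(4K)$ and $R$ is small in terms of $\ep$, then $\ep(|x|^2/R^2-1)$ is also a subsolution.

Next,
\begin{equation}\label{pol}
E\text{ is $\Gamma$-polar}\iff\text{each $x\in E$ has a small $r$ with }\gamma(E,x,r)=0 .
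\end{equation}
The functions $\psi_j$ prove one direction. For the other, take $v_i\in\mathcal U(E,x,r)$ with $\sup_{B_{2r}}v_i\ge-2^{-i}$. By \eqref{WH}, $v=\sum v_i$ is integrable in $B_{6r}$. It satisfies $P[v]\ge0$ and equals $-\infty$ on $E\cap B_r$.

Now let $E$ be nowhere dense and not $\Gamma$-polar. We construct a solution which does not extend. By \eqref{pol} there is $x_0$ with $\gamma(E,x_0,r)>0$ for all small $r$. Take $K$ for $|s|\le1$, and let $\ep=\kappa/(4K)$. With $r$ small in terms of $\ep$, set
$$
R=16r,\qquad Z=E\cap\overline B_r,\qquad\mathcal U=\mathcal U(E,x_0,r).
$$
Let $\mathcal V$ be the family of subsolutions $v$ in $B_R$ such that
$$
\ep(|x|^2/R^2-1)\le v\le b,\qquad v\le-\ep/2\ \text{ on }Z .
$$
It contains the lower barrier and is closed under finite maxima. Let $u=\sup_{\mathcal V}v$. By \eqref{down}, for $v\in\mathcal V$ the function $\hat v=(v-b)/(2\ep)$ satisfies the hypotheses of Theorem \ref{T1}.

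Apply Lemma \ref{L1} to $\hat v$, with $m=0$ and $d=1$, in a ball $B'$ with $2B'\subset B_R\setminus Z$. If $B'$ is small enough, then (iii) and \eqref{F3} show that $b+2\ep G\in\mathcal V$. By (ii), $u$ is locally Lipschitz in $B_R\setminus Z$, and is there a locally uniform limit of members of $\mathcal V$. Perron's argument \cite[Section 4]{CIL} shows that $F[u]=0$ in $B_R\setminus Z$. Clearly $u$ tends to $0$ at $\partial B_R$.

Suppose that $u|_{B_R\setminus E}$ extends to a continuous solution in $B_R$. As $E$ is nowhere dense, the extension equals $u$ off $Z$. Comparison with the strict subsolution $-b$ gives $u\ge-b$. So for each $y\in B_{8r}\setminus Z$ some $v\in\mathcal V$ has $\hat v(y)\ge-3KR^2/\ep$, while $\hat v\le-\frac14$ on $Z$.

Let $w$ be obtained from $\hat v$ by Theorem \ref{T1}. Then $\max\{16w,-1\}$ belongs to $\mathcal U$, and it exceeds $-\frac12$ at $y$ if $R$ is small. By Lemma \ref{L1} we can increase it, within $\mathcal U$, so that it is continuous near $y$. Taking finite maxima, we find for each compact subset of $B_{8r}\setminus Z$ a member of $\mathcal U$ which exceeds $-\frac12$ on that subset.

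Finally let $v\in\mathcal U$ be arbitrary. Write $\varrho=\operatorname{dist}(\cdot,Z)$, and choose $0<s<r/4$ with $v=-1$ on $\{\varrho\le2s\}$. Take $v_1\in\mathcal U$ with $v_1>-\frac12$ on $\{s\le\varrho\le2s\}$. The function equal to $v_1$ on $\{\varrho<2s\}$ and to $\max\{v_1,v/2\}$ on $\{\varrho>s\}$ is well defined and belongs to $\mathcal U$. Its supremum on $B_{2r}$ is at least $\frac12\sup_{B_{2r}}v$. Thus $\gamma(E,x_0,r)\le\frac12\gamma(E,x_0,r)$, a contradiction. This completes the proof of Theorem \ref{T2}. \eop

\section{Proof of Theorem \ref{T4}}

Let $E=\mathcal M\setminus\Omega$. Balls are centered at $x_0$, and their radii are powers of $2$. Write $\gamma(\rho)=\gamma(E,x_0,\rho)$ and $\mathcal U(\rho)=\mathcal U(E,x_0,\rho)$.

\subsection{}
Suppose that the series diverges, and that for some $\varphi$ and $\mathcal V$ as in the definition
$$
m:=\limsup_{x\to x_0}\sup_{\mathcal V}v(x)>\varphi(x_0).
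$$
Choose $0<\ep\le\kappa/(4K)$ with $\varphi(x_0)<m-4\ep$, and let $\eta=\ep/16$. Take $R=16r$ so small that $b\le\eta$, that $\varphi<m-4\ep$ on $\partial\Omega\cap B_R$, and that every $v\in\mathcal V$ is at most $m+\eta$ in $\Omega\cap B_R$. For $v\in\mathcal V$ put
$$
\hat v=\max\Big\{\frac{v-b-m-\eta}{2\ep},-1\Big\}\ \text{ in }\Omega\cap B_R,\qquad\hat v=-1\ \text{ on }E\cap B_R .
$$
This function equals $-1$ near $E\cap B_R$. By \eqref{down}, Theorem \ref{T1} applies to it and gives a function $w$ in $B_{8r}$. Then $v_1=\max\{2w,-1\}$ satisfies $P[v_1]\ge0$ and $v_1\ge4\hat v$, and it equals $-1$ near $E$.

Let $M(\rho)=\sup_{B_\rho}v_1$. For $\rho\le r$ the function $(v_1-M(8\rho))/(1+M(8\rho))$ belongs to $\mathcal U(\rho)$, unless $M(8\rho)=-1$. In either case
$$
1+M(2\rho)\le(1-\gamma(\rho))(1+M(8\rho)).
$$
The series diverges along the even or along the odd indices. So $M(\rho)\le-\frac12$ for some $\rho$ independent of $v$. In $\Omega\cap B_\rho$ we then have $\hat v\le-\frac18$, and hence $v\le m+2\eta-\ep/4=m-\ep/8$. This contradicts the definition of $m$.

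\subsection{}
Suppose that the series converges. Fix a small $r$, and set
$$
H(\rho)=\sup_{v\in\mathcal U(r)}\ \sup_{B_\rho}v,\qquad D(\rho)=H(2\rho)-H(\rho).
$$
Then $D(2r)\le-H(2r)=\gamma(r)$, and \eqref{WH} gives $D(\rho/2)\le CD(\rho)$ for $\rho\le2r$. We claim that there is a power $\tau=\tau(n)\le\frac14$ of $2$ such that
\begin{equation}\label{it}
D(\tau\rho)\le\tfrac12D(\rho)+C\gamma(\rho),\qquad\rho\le r .
\end{equation}

Let $0<s<1$. Choose $v\in\mathcal U(r)$ whose suprema on $B_\rho$ and on $B_{2\tau\rho}$ are within $s$ of $H(\rho)$ and $H(2\tau\rho)$. Let $G$ be given by Lemma \ref{L1} in $B_\rho$, with $m=H(2\rho)$ and $d=D(\rho)+s$, and extend it by $v$. Then $P[G]\ge0$ and $G\le0$. By (ii),
$$
G\ge H(2\tau\rho)-s-3C_1\tau d\qquad\text{in }B_{\tau\rho}.
$$
By \eqref{WH} there is $v'\in\mathcal U(\rho)$ with $\sup_{B_{\tau\rho}}v'\ge-C\tau^{-n}(\gamma(\rho)+s)$. The function $\max\{v,G+v'\}$ equals $v$ in $B_{8\rho}\setminus B_\rho$. Extended by $v$, it belongs to $\mathcal U(r)$. Hence
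$$
H(\tau\rho)\ge H(2\tau\rho)-s-3C_1\tau d-C\tau^{-n}(\gamma(\rho)+s).
$$
Taking $3C_1\tau\le\frac12$ and letting $s\to0$ proves \eqref{it}.

The sum of the $D(\rho)$ is finite. Summing \eqref{it}, we get, for $r$ small,
$$
-\lim_{\rho\to0}H(\rho)=\gamma(r)+\sum_{\rho\le r}D(\rho)\le C\sum_{\rho\le r}\gamma(\rho)<\frac1{16}.
$$

Take $K$ for $|s|\le1$, $\ep=\kappa/(4K)$ and $R=r$. For each $v\in\mathcal U(r)$ let $w$ be given by Theorem \ref{T1}. By \eqref{up}, the functions $\ep w-b$ form a bounded family of subsolutions in $B_r$. On $\partial(\Omega\cap B_r)$ they lie below the smooth subsolution
$$
\varphi=\frac\ep2\Big(\frac{|x|^2}{r^2}-1\Big).
$$
Arbitrarily near $x_0$ there are points where some $v\in\mathcal U(r)$ exceeds $-\frac1{16}$. These points lie in $\Omega$, and there $\ep w-b\ge-\ep/8-2Kr^2\ge-\ep/4$. Since $\varphi(x_0)=-\ep/2$, the point $x_0$ is not regular. \eop

\section{Proof of Theorem \ref{T5}}

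Rescale so that $r=1$. The curvature of $g$ is then bounded by a number $\ep$, which we may take as small as needed in terms of $n$. This persists when smaller balls are rescaled to unit size. Call a smooth function $u$ \emph{admissible} if $\nabla^2u\in\Gamma_k$, and write $\mu=\sigma_k(\nabla^2u)\,dv_g$. For admissible $u$ we have $0<P[u]^k\le\sigma_k(\nabla^2u)$.

We use two known results.

\medskip
\noindent{\bf(E)}\ (\cite{G1}; see also \cite{U}.) On a closed small ball, let $\psi(x,s)>0$ be smooth and nondecreasing in $s$. If $\underline u$ is admissible and $\sigma_k(\nabla^2\underline u)\ge\psi(x,\underline u)$, then $\sigma_k(\nabla^2u)=\psi(x,u)$ has an admissible solution $u\ge\underline u$ with the same boundary values.

\medskip
\noindent{\bf(W)}\ (\cite{HW}; \cite[Sections 4.5 and 6.3]{AH}.) For a finite measure $\nu$ on $\mathbb R^n$ let
$$
\mathbf W^\nu(x)=\int_0^1\Big(\frac{\nu(\{|y-x|<t\})}{t^{n-2k}}\Big)^{1/k}\frac{dt}t .
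$$
Then $\Cp\{\mathbf W^\nu>1\}\le C\nu(\mathbb R^n)$. If $\mathbf W^\nu\le1$ on a compact set $Z$, then $\nu(Z)\le C\Cp(Z)$.

\subsection{}
The first lemma adapts \cite[Section 4]{TW} to a curved metric. Write $\sigma_l=\sigma_l(\nabla^2u)$ and $e_l=|\nabla u|^{k-l}\sigma_l$ for $0\le l\le k$, and put $e_{-1}=0$.

\begin{lem}\label{L3}
Let $1\le R\le8$ and $\frac12\le\theta<1$. Let $u\le0$ be admissible in $B_R$, with $\sup_{B_{\theta R}}u\ge-d$.

{\rm(a)} $\int_{B_{\theta R}}e_l\le C(n,\theta)d^k$ for $0\le l\le k$.

{\rm(b)} Suppose that $H\in C^\infty(\overline B_{\theta R})$ and $0<c_1<\theta R$ satisfy
$$
P[H]\ge c_1d,\qquad H>u\ \text{ on }\overline B_{c_1},\qquad H<u\ \text{ on }\partial B_{\theta R}.
$$
If $\ep\le\ep(n,\theta,c_1)$, then $\mu(B_{\theta R})\ge c(n,c_1)d^k$.
\end{lem}

\pf Let $T_0=I$ and $T_l=\sigma_lI-T_{l-1}\nabla^2u$ be the Newton tensors. For $1\le l\le k-1$,
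\begin{equation}\label{newt}
0\le T_l\le\frac{k(n-l)}{n(k-l)}\,\sigma_lI,\qquad|\dv T_l|\le C\ep|\nabla u|\sigma_{l-1}.
\end{equation}
To see the first bound, delete an eigenvalue $\lambda_i$, and let $\sigma'_j$ be the symmetric functions of the others. These are positive for $j\le k-1$. From $\sigma_k>0$ and Newton's inequalities,
$$
\lambda_i>-\frac{\sigma'_k}{\sigma'_{k-1}}\ge-\frac{l(n-k)}{k(n-l)}\,\frac{\sigma'_l}{\sigma'_{l-1}} .
$$
Insert this in $\sigma_l=\sigma'_l+\lambda_i\sigma'_{l-1}$, and note that $\sigma'_l$ is the $i$th eigenvalue of $T_l$.

For the second bound, third derivatives enter $\dv T_l$ only through commutators, which are $O(\ep|\nabla u|)$. In an eigenframe their coefficients are the values of $\sigma_{l-1}$ on $n-2$ of the eigenvalues. These values are nonnegative, and their sum is a constant multiple of $\sigma_{l-1}$.

For $1\le l\le k$ let $V_l=|\nabla u|^{k-l}T_{l-1}\nabla u$. Then $|V_l|\le Ce_{l-1}$, and by \eqref{newt}
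\begin{equation}\label{div}
\begin{split}
\dv V_l&=ke_l-(k-l)|\nabla u|^{k-l-2}T_l(\nabla u,\nabla u)+O(\ep e_{l-2})\\
&\ge\frac{kl}ne_l-C\ep e_{l-2}.
\end{split}
\end{equation}
Integrating against cutoff functions and inducting on $l$, we bound each $\int e_l$ by $C\int|\nabla u|^k$ over a slightly larger ball.

For $l=1$, \eqref{div} says that $v=-u>0$ is a supersolution of the $(k+1)$-Laplace equation. Caccioppoli's inequality bounds $\int v^{-1-s}|\nabla v|^{k+1}$ locally by $C\int v^{k-s}$, for a fixed small $s>0$. H\"older's inequality and the weak Harnack inequality \cite[Chapter 3]{HKM} then bound $\int|\nabla v|^k$ locally by $C(\inf v)^k\le Cd^k$. This proves (a).

For (b), let $\tilde u$ be a regularized maximum of $u$ and $H$, extended by $u$. It is admissible and satisfies $u\le\tilde u\le0$. It equals $H$ on $B_{c_1}$ and $u$ near $\partial B_{\theta R}$. Integrate the identity in \eqref{div}, with $l=k$, for both $u$ and $\tilde u$. The boundary terms agree, and (a) controls the errors. Thus
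$$
c\,d^k\le\int_{B_{\theta R}}\sigma_k(\nabla^2\tilde u)\le\mu(B_{\theta R})+C\ep d^k ,
$$
which proves (b). \eop

\begin{lem}\label{L4}
Let $u\le0$ be admissible in $B_8$. Let $A=-\sup_{B_2}u$, and let $\nu$ be the restriction of $\mu$ to $B_4$. Then $\nu(\mathbb R^n)\le CA^k$, and
$$
c\,\mathbf W^\nu\le-u\le C(A+\mathbf W^\nu)\qquad\text{in }B_2 .
$$
\end{lem}

\pf The mass bound is Lemma \ref{L3}(a). Fix $x\in B_2$, and put $m(t)=\sup_{B_t(x)}u$ and $D(t)=m(2t)-m(t)>0$. After rescaling, Lemma \ref{L3}(a) gives $\mu(B_t(x))\le Ct^{n-2k}D(t)^k$ for $t\le2$. The lower bound follows by telescoping.

For the upper bound we show that, for some power $\tau=\tau(n)$ of $2$,
\begin{equation}\label{it2}
D(\tau t)\le\tfrac12D(2t)+C\big(t^{2k-n}\mu(B_{2t}(x))\big)^{1/k},\qquad t\le\tfrac14 .
\end{equation}
Rescale so that $t=1$, with $x$ as origin, and let $d=D(2)$. By (E), for small $s>0$ there is an admissible $H_0\ge u$ with $\sigma_k(\nabla^2H_0)=s$ in $B_2$ and $H_0=u$ on $\partial B_2$. We have $H_0\le m(4)$, and $\sup_{B_1}H_0\ge m(4)-Cd$ by \eqref{WH}. For small $s$, Corollary \ref{C2} gives $|\nabla H_0|\le Cd$ in $B_{1/2}$. So we can fix $\tau$ with $H_0\ge m(2\tau)-d/8$ on $\overline B_\tau$.

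If $D(\tau)>d/2$, then $H(y)=H_0(y)+d(|y|^2-5)/40$ exceeds $u$ on $\overline B_\tau$ and is less than $u$ on $\partial B_2$. Lemma \ref{L3}(b), applied to $u-m(4)$ and $H-m(4)$, gives $\mu(B_2)\ge cd^k$. This proves \eqref{it2}.

Now sum \eqref{it2} over dyadic $t$. The sum of the $D(t)$ over dyadic $t\le\frac12$ is $m(1)-u(x)$. By \eqref{WH}, $|m(1)|$ and the finitely many terms with $t>\tau/4$ are at most $CA$. The upper bound follows. \eop

\subsection{}
\noindent{\bf Proof of Theorem \ref{T5}.}\ Let $Z=E\cap\overline B_1$, and write $\gamma=\gamma(E,x,1)$ and $\mathcal U=\mathcal U(E,x,1)$. Let $v\in\mathcal U$, and let $Z'\subset B_2$ be a compact neighborhood of $Z$ on which $v=-1$. Choose a smooth $\chi$ with $|\chi|\le1$, $\chi=-1$ on $Z$ and $\chi=1$ outside $Z'$. Then $v\le\chi$. By (E), with $\underline u=|x|^2-64$, there is an admissible solution $u\le0$ of
$$
\sigma_k(\nabla^2u)=e^{N(u-\chi)}\ \text{ in }B_8,\qquad u=0\ \text{ on }\partial B_8 .
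$$

We claim that, uniformly as $N\to\infty$,
\begin{equation}\label{sand}
v-o(1)\le u\le\chi+o(1).
\end{equation}
At a positive maximum of $u-\chi$ we have $\nabla^2u\le\nabla^2\chi$, so $e^{N(u-\chi)}$ is bounded there independently of $N$. This gives the second inequality. For the first, fix $s>0$. If $v+s(|x|^2-64)-u$ had a maximum larger than $s$, then at that point $P[u]\ge s$ and $u-\chi<-s$. This would give $s^k\le e^{-Ns}$, which is false for large $N$.

Let $A=-\sup_{B_2}u$. By \eqref{sand}, $\max\{2u,-1\}\in\mathcal U$ for large $N$, and so
$$
\tfrac12\gamma\le A\le-\sup_{B_2}v+o(1).
$$

We first bound $\Cp(Z)$. If $A$ is below a small constant, then \eqref{sand} and Lemma \ref{L4} give $\mathbf W^\nu\ge c$ on $Z$. Hence $\Cp(Z)\le CA^k$ by (W). For larger $A$ this inequality is trivial. Letting $N\to\infty$ and minimizing over $v$, we get $\Cp(Z)\le C\gamma^k$.

For the converse assume $\gamma>0$. Since $u\ge-2$, Lemma \ref{L4} gives $\mathbf W^\nu\le C$ on $Z'$. Outside $Z'$ we have $\sigma_k(\nabla^2u)\le e^{-N}$. Hence (W) gives
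\begin{equation}\label{mass}
\mu(B_8)\le C\Cp(Z')+o(1).
\end{equation}

Outside $B_2$ we have $P[u]=o(A)$. So \eqref{WH} and Corollary \ref{C2} give $u\ge-CA$ on $\partial B_5$. The maximum principle then gives $u\ge CA(|x|^2-64)$ in $B_8\setminus B_5$. Thus $u>-A/4$ on $\partial B_{8\theta}$ for some $\theta=\theta(n)<1$. The function
$$
H=A\Big(\frac{|x|^2}{128}-\frac34\Big)
$$
is less than $u$ on this sphere and larger than $u$ on $\overline B_2$. By Lemma \ref{L3}(b), $A^k\le C\mu(B_8)$. Together with \eqref{mass}, this gives $\gamma^k\le C\Cp(Z')$. Finally let $Z'$ decrease to $Z$. \eop

\section{Appendix A}

The reflection which exchanges $x$ and $y$ is useless when all the vectors $\xi_i$ below are orthogonal to $x-y$. A slightly tilted reflection always works.

\begin{lem}\label{LA}
Let $g$ be $C^1$-close to the Euclidean metric in a ball containing the points $x\ne y$. Put $r=|y-x|$ and $e=(y-x)/r$. Let $0<\beta\le1$, and let $\xi_1,\dots,\xi_n$ satisfy $\sum|\xi_i|^2_{g(x)}=1$. Then there is a linear isometry $Q$ from $(\mathbb R^n,g(x))$ to $(\mathbb R^n,g(y))$ such that the vectors $\zeta_i=Q\xi_i-\xi_i$ satisfy
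$$
\sum_i\big[\beta(e\cdot\zeta_i)^2-|\zeta_i^\perp|^2\big]\ge c\beta^2-Cr^2 .
$$
Here $\zeta^\perp=\zeta-(e\cdot\zeta)e$, and $c,C$ depend only on $n$.
\end{lem}

\pf We may assume $|\xi_1|^2_{g(x)}\ge1/n$. Let $\theta=\sqrt\beta/10$ and $\nu=e\pm\theta\xi_1$, with the sign chosen so that $|\langle\xi_1,\nu\rangle_{g(x)}|\ge\theta/n$. Then $e\cdot\nu\ge\frac45$ and $|\nu^\perp|\le2\theta$.

Let $R$ be the $g(x)$-orthogonal reflection with $R\nu=-\nu$. Then $R\xi_i-\xi_i=t_i\nu$ with $|t_1|\ge c\theta$. Put $Q=g(y)^{-1/2}g(x)^{1/2}R$, so that $\zeta_i=t_i\nu+O(r)$. The sum in question is at least
$$
\Big(\frac\beta2(e\cdot\nu)^2-2|\nu^\perp|^2\Big)\sum_it_i^2-Cr^2\ge\frac\beta5\,t_1^2-Cr^2\ge c\beta^2-Cr^2 .
$$
\eop

\section{Appendix B. Proof of Corollary \ref{C1}}

The statements about viscosity solutions follow from Theorems \ref{T2}, \ref{T4} and \ref{T5}, together with \eqref{pol}. Both the extension in Section 3.2 and the solution constructed in Section 3.3 are locally Lipschitz. So it remains to prove the following.

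\begin{lem}
A locally Lipschitz viscosity solution $u$ of \eqref{yam} is smooth.
\end{lem}

\pf Take $F$ as in Example \ref{ex}. It is locally Lipschitz in $s$, uniformly in the other variables. By \eqref{F3}, $P[u]\ge-C$. Fix a smooth orthonormal frame. Each $a\in\mathcal A$ then defines a linear operator with smooth coefficients, and $a^{ij}(x)\partial_{ij}u\ge-C$. This also holds in the sense of distributions \cite{I}. The commutator of the operator with mollification is bounded by $C\operatorname{Lip}u$. Hence the mollifications $u_\rho$ satisfy $P[u_\rho]\ge-C$, uniformly in $\rho$.

For $A$ large and $r$ small, $u_\rho+A(|x|^2-r^2)$ is therefore a smooth subsolution of \eqref{yam} in $\overline B_r$. Guan \cite{G2} proved that, on a compact manifold with boundary, a smooth subsolution of \eqref{yam} lies below a smooth solution with the same boundary values. Call this solution $v_\rho$. Since $\tr W[v_\rho]>0$, we have $\Delta v_\rho\ge-C$. Thus $|v_\rho-u|\le Cr$ for $\rho\le r$.

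Let $q=2r^2-|x|^2$. Suppose $|u-v_\rho|/q$ has a positive maximum $s$ at an interior point. Then $sr^2\le Cr$, and one of the functions $v_\rho\pm sq$ is a test function for $u$ there. Its gradient is bounded by $\operatorname{Lip}u$. Subtracting the two equations and using \eqref{F1} and \eqref{F2}, we get $s\le Csr$. This is false for small $r$.

It follows that $|u-v_\rho|\le2\max_{\partial B_r}|u-u_\rho|\to0$. Uniformly bounded solutions of \eqref{yam} satisfy interior $C^2$ estimates \cite{GW,Ch}. The Evans--Krylov and Schauder theories then give interior estimates of all orders for $v_\rho$, so $u$ is smooth. \eop

\end{document}
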